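\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarkintro}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\Hil}{\mathcal H}
\DeclareMathOperator{\syl}{syl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Err}{Err}

\title[Residually finite incubulable pseudomanifold groups]{Residually finite incubulable hyperbolic $3$-pseudomanifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
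We construct a closed aspherical $3$-pseudomanifold whose fundamental group is hyperbolic and residually finite, but not cubulable. Manning and Ruffoni asked for residually finite examples of this kind. The group contains no infinite Kazhdan subgroup: what prevents a cubulation is a free subgroup with relative property (T). We also obtain a closed aspherical $4$-manifold whose fundamental group has the same properties.

\textbf{Keywords}: Pseudomanifold, hyperbolic group, residual finiteness, cubulation, relative property (T).

MSC class: 20F67 (primary), 20E26, 22D55 (secondary)
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsubsection*{Pseudomanifold groups}
A \emph{closed $3$-pseudomanifold} is a finite $3$-complex in which every vertex link is a closed connected orientable surface. Such a space is a $3$-manifold away from finitely many points, and one may ask how much of the theory of $3$-manifold groups survives the singularities.

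The fundamental group of a closed $3$-manifold is residually finite \cite{Hem}. If it is hyperbolic then it is also \emph{cubulable}, that is, it acts properly and cocompactly on a CAT(0) cube complex \cite{BW}. Manning and Ruffoni \cite{MR} showed that the second statement fails for aspherical $3$-pseudomanifolds. They start from a $2$-complex, the \emph{seed}, whose fundamental group is hyperbolic and has property (T), thicken it, and close it up by reflections. Jankiewicz and Schreve \cite{JS} then gave a construction of this type for general seeds.

The seeds of \cite{MR} come from \cite{LMW}, and their groups are not known to be residually finite. Manning and Ruffoni ask whether their groups are residually finite, or whether some variant of the construction gives groups that are residually finite and still not cubulable \cite[Section 6]{MR}. There is a tension between the two requirements. Hyperbolic groups need not be residually finite \cite{OAI,ST}, and the main tool for proving that a given one is, namely Agol's theorem \cite{Agol13}, requires a cubulation.

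\subsubsection*{Main results}
We show that such a variant exists. Recall that a pair of groups $F\le \Lambda$ has \emph{relative property (T)} if every unitary representation of $\Lambda$ with almost invariant vectors has a non-zero $F$-invariant vector.

\begin{thmintro}[Dimension three]\label{thm:three}
There is a closed orientable aspherical $3$-pseudomanifold whose fundamental group $\Lambda$ has the following properties.
\begin{enumerate}
\item $\Lambda$ is hyperbolic and residually finite.
\item There is a non-abelian free subgroup $F\le\Lambda$ with relative property (T). Consequently $\Lambda$ does not have the Haagerup property, has no metrically proper action on a CAT(0) cube complex, and is not virtually RFRS.
\item No infinite subgroup of $\Lambda$ has property (T).
\end{enumerate}
\end{thmintro}

The consequences listed in (2) are those of \cite[Corollary 1.4]{MR}. By (3), the obstruction used there is absent from our group.

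One dimension higher the singularities can be avoided. Closed aspherical manifolds with residually finite hyperbolic fundamental group and without the Haagerup property are known from dimension $8$ on: there are the quaternionic hyperbolic manifolds, and see also \cite{LR}. In dimension $4$, real and complex hyperbolic manifolds have fundamental groups with the Haagerup property.

\begin{thmintro}[Dimension four]\label{thm:four}
There is a closed orientable aspherical $4$-manifold whose fundamental group satisfies (1), (2) and (3) of Theorem \ref{thm:three}.
\end{thmintro}

Both theorems follow from the next two statements. The first uses Davis' reflection trick \cite{Davis}, applied to a thickening as in \cite{MR,JS}. The point for us is that hyperbolicity and residual finiteness can be preserved together, with no assumption on the geometry of the seed.

\begin{thmintro}[Closing up]\label{thm:close}
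Let $G$ be the fundamental group of a finite aspherical $2$-complex. There is a closed orientable aspherical $3$-pseudomanifold $P$ such that $\pi_1(P)$ retracts onto $G$, and the kernel of the retraction embeds in a right-angled Coxeter group. If $G$ is hyperbolic then so is $\pi_1(P)$, and if $G$ is residually finite then so is $\pi_1(P)$. The same holds with ``$4$-manifold'' in place of ``$3$-pseudomanifold''.
\end{thmintro}

Most of the paper is spent on the second statement, which provides a seed that is residually finite for an elementary reason. A semidirect product of finitely generated free groups is residually finite, by a theorem of Mal'cev.

\begin{thmintro}[The seed]\label{thm:seed}
There are finitely generated non-abelian free groups $F$ and $F'$, and a hyperbolic group $G=F\rtimes F'$, such that $F\le G$ has relative property (T).
\end{thmintro}

The group $F'$ cannot be cyclic here, since hyperbolic free-by-cyclic groups are cubulable \cite{HW}.

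\begin{remarkintro}
The pseudomanifolds of \cite{MR} carry locally CAT($-1$) metrics. We prove that ours is aspherical with hyperbolic fundamental group, but we do not construct such a metric. We also do not decide whether the particular groups of \cite{MR} are residually finite.
\end{remarkintro}

\subsection{Open questions}

\begin{question}
Can the pseudomanifold in Theorem \ref{thm:three} be chosen locally CAT($-1$)? Can its fundamental group be chosen linear?
\end{question}

Our group surjects onto a free group, so the following remains untouched by our method.

\begin{question}
Is there a closed aspherical $3$-pseudomanifold whose fundamental group is hyperbolic, residually finite, and has property (T)?
\end{question}

\subsection{Outline of proofs}

We describe the construction of the seed. Let a free group $\Gamma$ act on $F_n$ through the whole of $\Aut(F_n)$. For large $n$ we prove a spectral inequality for cocycles of $F_n$ with coefficients in a representation of $F_n\rtimes\Gamma$. Following Ozawa \cite{Oza}, we record it as a sum of squares. The inequality then follows from finitely many instances of the group relations, so it survives, with a small error, when the relations fail on a sparse set.

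The group $F_n\rtimes\Gamma$ is far from hyperbolic. We therefore cut a finite cover of a presentation complex along a sparse set of vertices, chosen so that no long annulus survives. Extra letters are inserted to make the result free-by-free again. This gives a hyperbolic \emph{block}, which satisfies the inequality up to an error that is a quadratic form of small trace.

A given cocycle could still be concentrated where the error is large. To rule this out we take a large free group, and partition its basis into blocks in many random ways. Each partition gives an action of $\Gamma$. Averaging over the partitions turns small trace into small norm, and a ping-pong argument shows that hyperbolicity persists.

\subsection{Outline of sections}
Section \ref{sec:setting} collects criteria for hyperbolicity and for relative property (T). The spectral inequality is proved in Section \ref{sec:ineq}, and the sparse set is found in Section \ref{sec:cut}. We build the block in Section \ref{sec:block} and prove Theorem \ref{thm:seed} in Section \ref{sec:average}. Section \ref{sec:close} contains the proofs of Theorems \ref{thm:close}, \ref{thm:three} and \ref{thm:four}.

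\section{Setting and main tools}\label{sec:setting}

\subsection{Free-by-free groups}
We write $F(A)$ for the free group on a finite set $A$, whose elements we call \emph{letters}. For $v\in F(A)$, let $|v|$ be the word length, and let $\syl(v)$ be the number of maximal powers of letters in the reduced word. For instance $\syl(a^3b^{-1}a)=3$. Actions on free groups are on the right, so $v^\gamma=\gamma^{-1}v\gamma$ in a semidirect product.

Suppose that $\Gamma=F(T)$ acts on $F(A)$. An \emph{orbit segment} of length $m\geq1$ is a sequence $v_0,\dots,v_m$ with $v_0\neq1$ and $v_i=v_{i-1}^{t_i}$, where $t_1\cdots t_m$ is a reduced word in $T^{\pm1}$. The presentation complex of
\[
F(A)\rtimes\Gamma=\langle A,T\mid t^{-1}at=a^t\rangle
\]
is a graph of graphs, hence aspherical.

We shall use three known results.

\begin{theorem}[Bestvina--Feighn \cite{BF}; see also \cite{Kap}]\label{thm:BF}\leavevmode
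\begin{enumerate}[label=(\alph*)]
\item Consider a finite graph of hyperbolic groups whose edge groups are finitely generated and quasi-isometrically embedded in the vertex groups. If all sufficiently long segments of the Bass--Serre tree have trivial pointwise stabiliser, then the fundamental group is hyperbolic.
\item Suppose that for every $\lambda$ there is $r$ such that all orbit segments of length $2r$ satisfy $|v_0|+|v_{2r}|\geq\lambda|v_r|$. Then $F(A)\rtimes\Gamma$ is hyperbolic.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 7.11]{Bow}, \cite{Osin}}]\label{thm:rel}
A hyperbolic group is hyperbolic relative to any finite malnormal collection of quasiconvex subgroups. Hence any finite presentation relative to such a collection has linear relative Dehn function.
\end{theorem}

\begin{theorem}[{\cite[Theorem 5.2]{BFH}}]\label{thm:BFH}
There is a hyperbolic group of the form $F_3\rtimes F_2$.
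\end{theorem}

\subsection{Separated actions}

\begin{definition}
An action of $\Gamma=F(T)$ on $F(A)$ is \emph{separated} if there is a constant $K$ such that every orbit segment $v_0,\dots,v_m$ satisfies
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\syl(v_0)+\syl(v_m)\geq5$;
\item\label{S2} $\sum_{i=0}^m|v_i|\leq K\big(\syl(v_0)+\syl(v_m)\big)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:S2}
Condition \ref{S2} holds if and only if $G=F(A)\rtimes\Gamma$ is hyperbolic and no letter is conjugate in $G$ to another letter or to the inverse of another letter. In this case $\Gamma$ is malnormal in $G$.
\end{lemma}

\begin{proof}
Assume \ref{S2}. Given an orbit segment of length $2r$, set $S_k=\sum_{|i-r|\leq k}|v_i|$. Applying \ref{S2} to subsegments gives $S_k\leq K(S_k-S_{k-1})$ for $1\le k\le r$. Hence
\[
|v_0|+|v_{2r}|\geq K^{-1}(1+1/K)^r|v_r|,
\]
and $G$ is hyperbolic by Theorem \ref{thm:BF}(b). If $a^\gamma$ were conjugate in $F(A)$ to $b^{\pm1}$ for letters $a\neq b$, then $\gamma\ne1$, and $v_0=a^k$ would violate \ref{S2} for large $k$.

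Conversely, assume the two conditions. The subgroup $\Gamma$ is a retract, hence quasiconvex. It is malnormal: if $f\gamma f^{-1}\in\Gamma$ with $1\neq f\in F(A)$ and $1\neq\gamma\in\Gamma$, then $f$ and $\gamma$ generate $\Z^2$. The subgroups $\langle a\rangle$, $a\in A$, are maximal cyclic and pairwise non-conjugate in the torsion-free hyperbolic group $G$. Together with $\Gamma$ they therefore form a malnormal collection.

Let $v_m=v_0^\gamma$. By Theorem \ref{thm:rel}, the word $\gamma^{-1}v_0\gamma v_m^{-1}$ is a product of at most $K'(\syl(v_0)+\syl(v_m))$ conjugates of relators, for some constant $K'$. In the universal cover of the presentation complex, the corresponding loop bounds a unique cellular $2$-chain. This chain is made of $m$ strips with no cell in common, and the $i$-th strip has $|v_{i-1}|$ or $|v_i|$ cells. These two numbers have bounded ratio, so \ref{S2} follows.
\end{proof}

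\begin{lemma}\label{lem:P}
There is a finitely generated free group of rank at least $4$ with a separated action on $F_3$.
\end{lemma}

\begin{proof}
Start from Theorem \ref{thm:BFH}. No non-trivial element of $F_2$ fixes a non-trivial conjugacy class of $F_3$. So only finitely many $\gamma\in F_2\setminus\{1\}$ send a letter to a conjugate of a letter or of its inverse. A finite-index subgroup that avoids them satisfies \ref{S2}, by Lemma \ref{lem:S2}. In that subgroup, \ref{S2} bounds the length of an orbit segment violating \ref{S1}, so only finitely many elements are responsible for violations. Pass to a further subgroup, of finite index at least $3$, that avoids these. It satisfies \ref{S1}, and it satisfies \ref{S2} by Lemma \ref{lem:S2} again.
\end{proof}

\begin{lemma}[Ping-pong]\label{lem:pingpong}
Let $\mathcal P_1,\dots,\mathcal P_M$ be partitions of a finite set $E$, such that a part of $\mathcal P_i$ and a part of $\mathcal P_j$ share at most one letter whenever $i\neq j$. For each $j$, let a finitely generated free group $\Gamma_j$ act on $F(E)$, preserving $F(U)$ for every $U\in\mathcal P_j$ and acting on it in a separated way. Then each $\Gamma_j$ has a separated action on $F(E)$, and $F(E)\rtimes(\Gamma_1*\dots*\Gamma_M)$ is hyperbolic.
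\end{lemma}

\begin{proof}
Decompose a word into maximal subwords lying in the factors $F(U)$, $U\in\mathcal P_j$, and call these its \emph{$j$-pieces}. The group $\Gamma_j$ acts piece by piece, and both $|\cdot|$ and $\syl$ are additive over pieces. This proves the first assertion.

Now consider an orbit segment for the free product, along $\gamma_1\cdots\gamma_r$, where $1\neq\gamma_i\in\Gamma_{j_i}$ and $j_i\neq j_{i+1}$. Let $w_i=v_0^{\gamma_1\cdots\gamma_i}$, and let $N_i$ be the common number of $j_i$-pieces of $w_{i-1}$ and $w_i$. By \ref{S1},
\[
5N_i\leq\syl(w_{i-1})+\syl(w_i).
\]
Two distinct letters lie in a common part of at most one partition. So for $0<i<r$, each junction between consecutive maximal powers in $w_i$ separates two $j_i$-pieces or two $j_{i+1}$-pieces. Thus $\syl(w_i)\leq N_i+N_{i+1}$.

Put $s=\syl(w_0)+\syl(w_r)$ and $S=\sum_{0<i<r}\syl(w_i)$. The two inequalities give $S\leq2\sum N_i\leq\frac25(s+2S)$, that is, $S\leq2s$. Adding up \ref{S2} for $\gamma_1,\dots,\gamma_r$, we bound the sum of the lengths along the whole segment by $K(s+2S)\leq5Ks$. Lemma \ref{lem:S2} concludes the proof.
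\end{proof}

\subsection{A spectral criterion}
From now on representations are orthogonal, on real Hilbert spaces; this covers unitary ones. We often omit the representation from the notation. A \emph{Laplacian} is an element $\sum_gc_g(1-g)$ of a real group ring with $c_g=c_{g^{-1}}\geq0$. It acts as a positive self-adjoint operator. For a finite set $S$ of group elements we put $\Delta_S=\sum_{s\in S}(2-s-s^{-1})$, so that $\langle\Delta_S\xi,\xi\rangle=\sum_{s\in S}\|s\xi-\xi\|^2$.

The following is the familiar heat flow argument from curvature inequalities of Bakry--\'Emery type.

\begin{lemma}\label{lem:bochner}
Let $F\leq G$ be generated by a finite set $S$. Suppose that there are a Laplacian $L\in\R[G]$ and $\delta>0$ such that
\[
\langle\Delta_S\xi,L\xi\rangle\geq\delta\langle\Delta_S\xi,\xi\rangle
\]
for every vector $\xi$ in every representation of $G$. Then $F\le G$ has relative property (T).
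\end{lemma}

\begin{proof}
In a representation with almost invariant vectors, the spectral subspace of $L$ for $[0,\delta/2]$ contains a vector $\xi\neq0$. For $s\ge0$ let $h(s)=\langle\Delta_Se^{sL}\xi,e^{sL}\xi\rangle$. The hypothesis gives $h'\geq2\delta h$, so $h(s)\geq e^{2\delta s}h(0)$. On the other hand $h(s)\leq\|\Delta_S\|e^{\delta s}\|\xi\|^2$. Hence $h(0)=0$, and $\xi$ is $F$-invariant.
\end{proof}

\section{An inequality for automorphisms of free groups}\label{sec:ineq}

The goal of this section is Proposition \ref{prop:sos}. It is related to property (T) for $\Aut(F_n)$ \cite{KNO,KKN}, which we do not use. Arguments for property (T) that let $n$ tend to infinity, as ours does, appear in \cite{FSS}, following Nitsche.

Let $F_n=F(\{a_1,\dots,a_n\})$. Let a finitely generated free group $\Gamma$ act on $F_n$ through a surjection onto $\Aut(F_n)$, and set $G_0=F_n\rtimes\Gamma$. Given a representation $(\pi,\Hil)$ of $G_0$, a \emph{cocycle} is a map $b\colon F_n\to\Hil$ with $b(ff')=b(f)+\pi(f)b(f')$. We identify it with the vector $(b(a_i))_i\in\Hil^n$. An element $g\in\Gamma$ acts on cocycles by $(gb)(f)=\pi(g)b(f^g)$.

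In terms of Fox derivatives, $gb=\pi(J_g)b$, where
\[
J_g=\Big(g\,\frac{\partial (a_i^g)}{\partial a_j}\Big)_{i,j}\in M_n(\R[G_0]).
\]
We also use the row $D=(1-a_1^{-1},\dots,1-a_n^{-1})$, for which $\pi(D)b=\sum_i\big(b(a_i)+b(a_i^{-1})\big)$.

\begin{prop}\label{prop:sos}
If $n$ is odd and large enough, there are numbers $c_g=c_{g^{-1}}\geq0$, for $g\in\Gamma$, almost all zero, such that
\[
Q=\sum_gc_g\Big(I-\tfrac12(J_g+J_g^*)\Big)+\tfrac1{10}D^*D-I
\]
is a finite sum of elements $X^*X$ with $X\in M_n(\R[G_0])$.
\end{prop}

We first show that no cocycle violates all the inequalities in question.

\begin{lemma}\label{lem:nococycle}
Let $n=2k+1$ be large. There is no cocycle $b$, for any representation of $G_0$, with $\|b\|^2=n$, $\|\pi(D)b\|^2\leq10n$, and
\begin{equation}\label{eq:hyp}
\langle gb,b\rangle+\langle g^{-1}b,b\rangle\geq2n\qquad\text{for all }g\in\Gamma.
\end{equation}
\end{lemma}

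\begin{proof}
Suppose that $b$ is such a cocycle, and write $b_i=b(a_i)$.

\emph{Symmetry.} If $g$ permutes the set $\{a_i^{\pm1}\}$, then it acts isometrically on cocycles, and \eqref{eq:hyp} forces $gb=b$. That is,
\begin{equation}\label{eq:sym}
\pi(g)b(f^g)=b(f)\qquad\text{for all }f\in F_n.
\end{equation}
In particular the kernel of $\Gamma\to\Aut(F_n)$, which is normal in $G_0$, fixes all values of $b$. Restricting to its fixed vectors, we may replace $\Gamma$ by $\Aut(F_n)$.

By \eqref{eq:sym}, the vectors $b(a_i^{\pm1})$ have norm $1$, and the inner products $\langle b(a_i^{\pm1}),b(a_j^{\pm1})\rangle$ with $i\neq j$ have a common value $\beta$, for all choices of signs. Setting $\kappa=\langle b(a_1),b(a_1^{-1})\rangle$, we get $\|\pi(D)b\|^2=2n\big(1+\kappa+(2n-2)\beta\big)$. This lies in $[0,10n]$, so $|\beta|\leq3/(n-1)$.

\emph{Simultaneous transvections.} Fix $j$. For a set $U$ of indices not containing $j$, let $g_U$ send $a_i$ to $a_ia_j$ for $i\in U$ and fix the other letters. Expanding \eqref{eq:hyp} for $g_U$ gives
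\begin{equation}\label{eq:psi}
\psi(U):=\sum_{l=1}^n\|\pi(g_U)b_l-b_l\|^2\leq\sum_{\epsilon=\pm1}\sum_{i\in U}\big\langle\pi(g_U^\epsilon a_i)b(a_j^\epsilon),b_i\big\rangle.
\end{equation}
For $i\in U$ we have $g_U^\epsilon a_i=a_ig_U^\epsilon a_j^{-\epsilon}$. Since $\pi(f^{-1})b(f)=-b(f^{-1})$, the summand on the right equals $\langle\pi(g_U^\epsilon)b(a_j^{-\epsilon}),b(a_i^{-1})\rangle$. The first entry no longer depends on $i$, and therefore
\[
\psi(U)\leq2\Big\|\sum_{i\in U}b(a_i^{-1})\Big\|\leq4\sqrt{|U|}.
\]

A permutation of the letters that fixes $j$ and preserves $U$ commutes with $g_U$. So by \eqref{eq:sym} the $l$-th summand of $\psi(U)$ is constant for $l\in U$, and also constant for $l\notin U\cup\{j\}$. Given $i\neq j$, choose $U\ni i$ with $|U|=k$, and let $U'=U\setminus\{i\}$. The $i$-th summands of $\psi(U)$ and $\psi(U')$ are then at most $4/\sqrt k$. Hence the transvection $\rho_{ij}=g_{\{i\}}=g_{U'}^{-1}g_U$ satisfies
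\[
\|\pi(\rho_{ij})b_i-b_i\|\leq4k^{-1/4}.
\]

\emph{Single transvections.} We feed this back into \eqref{eq:psi}, with $U=\{i\}$. Each of the two terms on the right is
\[
\big\langle\pi(a_i)b(a_j^\epsilon),\pi(\rho_{ij}^{-\epsilon})b_i\big\rangle\leq\big\langle\pi(a_i)b(a_j^\epsilon),b_i\big\rangle+4k^{-1/4}=-\beta+4k^{-1/4}.
\]
So $\psi(\{i\})\leq\varepsilon^2:=8k^{-1/4}+3/k$. Thus every $\rho_{ij}$ moves every $b_l$ by at most $\varepsilon$.

\emph{Contradiction.} Let $\lambda$ send $a_2$ to $a_1a_2$ and fix the other letters. It is the conjugate of $\rho_{21}^{-1}$ by the inversion of $a_2$, and that inversion fixes $b_1$. So $\lambda$ also moves $b_1$ by at most $\varepsilon$. The product $\sigma=\lambda\rho_{12}^{-1}\rho_{21}$, applied from left to right, sends $a_1$ to $a_2^{-1}$ and $a_2$ to $a_1$. By \eqref{eq:sym}, $\pi(\sigma)b_1=b_2$. Hence $2-2\beta=\|b_2-b_1\|^2\leq9\varepsilon^2$, which is false for large $k$.
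\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sos}]
This is the separation argument of \cite{Oza}. Let $\Sigma$ be the cone of sums of squares in the space of self-adjoint matrices. The identity $I$ is an algebraic interior point of $\Sigma$, because, in terms of matrix units,
\[
(E_{ii}\pm gE_{ij})^*(E_{ii}\pm gE_{ij})=E_{ii}+E_{jj}\pm(gE_{ij}+g^{-1}E_{ji}).
\]
Suppose that the convex set of all matrices $Q$ as in the statement misses $\Sigma$. Then there is a linear functional $\varphi$ with $\varphi(I)=n$ that is non-negative on $\Sigma$ and non-positive on every $Q$. Extend it to all matrices by requiring $\varphi(X^*)=\varphi(X)$.

On row vectors $x,y\in\R[G_0]^n$, the form $\varphi(x^*y)$ is positive semidefinite and invariant under left multiplication by $G_0$. It therefore defines a representation $\pi$. If $b(a_i)$ is the class of the $i$-th basis row, then $\varphi(X)=\langle\pi(X)b,b\rangle$ for all $X$. Taking all $c_g=0$ gives $\|\pi(D)b\|^2\leq10n$, and letting $c_g=c_{g^{-1}}\to\infty$ gives \eqref{eq:hyp}. This contradicts Lemma \ref{lem:nococycle}.
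\end{proof}

\section{Cutting all long ladders}\label{sec:cut}

In this section $G=F(A)\rtimes F(T)$ is arbitrary. We find a sparse periodic subset of $G$ that meets everything that could become a long annulus.

A \emph{fibre} is a coset of $F(A)$, viewed as a tree in the Cayley graph of $G$. Right multiplication by $t\in T^{\pm1}$ is a uniformly bi-Lipschitz bijection between the vertex sets of two fibres. A \emph{ladder} of length $m$ consists of a reduced word $t_1\cdots t_m$ and of bi-infinite geodesics $L_0,\dots,L_m$ in fibres, where $L_i$ is the geodesic at finite Hausdorff distance from $L_{i-1}t_i$ in the fibre containing that set.

\begin{prop}\label{prop:cut}
For every $p\in(0,1)$ there are an integer $m$, a finite quotient $V$ of $G$, and a subset $B\subseteq V$ with $|B|\leq p|V|$, such that:
\begin{enumerate}
\item elements of $F(A)$ of length $1$ or $2$ are non-trivial in $V$;
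\item in every ladder of length $m$, fewer than $m/2$ of the lines avoid the preimage of $B$.
\end{enumerate}
\end{prop}

\begin{proof}
In a ladder, right multiplication by $t_i$ on $L_{i-1}$ is uniformly close to a homeomorphism $L_{i-1}\to L_i$, since every quasi-isometry between lines is close to one. Fix an integer $\ell$ and a point $x_0\in L_0$. For $y_0\in L_0$, let $x_i,y_i\in L_i$ be the successive images under these homeomorphisms. As $y_0$ moves away from $x_0$, the quantity $\min_id(x_i,y_i)$ varies continuously from $0$ to $\infty$. Stop when it equals $\ell+1$, and move all points to nearest vertices. We obtain vertices $x_i,y_i\in L_i$ with
\begin{equation}\label{eq:strip}
d(x_{i-1}t_i,x_i)\leq\rho,\qquad d(y_{i-1}t_i,y_i)\leq\rho,\qquad\ell\leq\min_id(x_i,y_i)\leq\ell+2.
\end{equation}
Here distances are taken in fibres, and $\rho$ depends only on $G$.

Call a \emph{strip} any choice of a reduced word $t_1\cdots t_m$, of vertices satisfying \eqref{eq:strip}, and of at least $m/2$ indices in $\{0,\dots,m\}$. Its \emph{support} is the set of vertices on the segments $[x_i,y_i]$, for the chosen indices $i$. The fibres involved are distinct, so a support has at least $\ell m/2$ elements. It suffices to find $B$ whose preimage meets every support.

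Up to left translation, a strip is determined by its word, its indices, its $2m$ offsets of length at most $\rho$, and the position and label of one shortest segment. So there are at most $C_\ell C^m$ strips up to translation, where $C$ is independent of $\ell$ and $m$, and $C_\ell$ is independent of $m$. Choose $\ell$ with $C(1-p/2)^{\ell/2}\leq1/2$, and then $m$ with $C_\ell2^{-m}\leq p/2$. Since $G$ is residually finite, it has a finite quotient $V$ that satisfies (1) and into which every support injects.

Choose each element of $V$ independently with probability $p/2$. The supports have at most $|V|C_\ell C^m$ images in $V$. The expected number of images containing no chosen element is at most $|V|C_\ell2^{-m}\le p|V|/2$. Add one element from each of these. The resulting set meets all the images and has expected size at most $p|V|$.
\end{proof}

\section{The building block}\label{sec:block}

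We now construct a separated action that satisfies the inequality of Lemma \ref{lem:bochner} up to a controlled error.

For the rest of the construction we fix the following data.
\begin{itemize}
\item A free group $\Gamma=F(T)$ of rank at least $4$ with a separated action on $F_3$ (Lemma \ref{lem:P}).
\item An integer $n$ as in Proposition \ref{prop:sos}, and a surjection $\Gamma\to\Aut(F_n)$. This exists because $\Aut(F_n)$ has four generators.
\item Numbers $c_g$ and a decomposition of $Q$ into squares, as in that proposition. We set $L=\sum_gc_g(1-g)$.
\end{itemize}
The block depends on two more parameters, an integer $d\geq1$ and $p\in(0,1)$. In this section \emph{bounded} means bounded in terms of the data above, independently of $d$ and $p$.

\subsection{Definition}
Let $A=\{a_{i,k}:1\le i\leq n,\ 1\le k\leq d\}$, so that $F(A)$ is the free product of $d$ copies of $F_n$. Let $\Gamma$ act on each copy. Take $m$, $V$ and $B$ from Proposition \ref{prop:cut}, applied to $F(A)\rtimes\Gamma$ and $p$.

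Let $Y$ be the graph with vertex set $V$ and edge set $\E=V\times A$, where $(x,a)$ goes from $x$ to $xa$. It has no loops and no multiple edges. For $x\in V$ and $f\in F(A)$, let $[x,f]\in F(\E)$ be the product of the edges along the path that starts at $x$ and has label $f$.

Let $Y_B$ be obtained from $Y$ by splitting each vertex of $B$ into vertices of valence one. It has the same edges as $Y$, and we write $e^-,e^+$ for the initial and terminal vertices of $e\in\E$ in $Y_B$. Let $C$ be the set of pairs $(y,t)$, where $y$ is a vertex of $Y_B$ and $t\in T$.

For each $c\in C$ and $r\in\{1,2,3\}$, take a copy $P_{c,r}$ of $F_3$ with its separated $\Gamma$-action, and let $u_{c,r}$ be one of its letters. Set $u_c=u_{c,1}u_{c,2}u_{c,3}$. Let $\mathcal J$ be the set of letters of all the $P_{c,r}$, and let $\A=\E\sqcup\mathcal J$. We extend the action of $\Gamma$ from $F(\mathcal J)$ to $F(\A)$ by
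\begin{equation}\label{eq:action}
e^t=u_{(e^-,t)}\,[xt,a^t]\,u_{(e^+,t)}^{-1}\qquad\text{for }e=(x,a)\in\E,\ t\in T.
\end{equation}

This does define automorphisms. The assignment $(x,a)\mapsto[xt,a^t]$ is an automorphism of $F(\E)$, with inverse $(x,a)\mapsto[xt^{-1},a^{t^{-1}}]$. Combine it with the action of $t$ on $F(\mathcal J)$. The result differs from \eqref{eq:action} by an automorphism that fixes $\mathcal J$ and multiplies each $e\in\E$ on both sides by elements of $F(\mathcal J)$. This description also shows that $t^{\pm1}$ sends each letter to a word of bounded length.

The \emph{block} is the group $G_1=F(\A)\rtimes\Gamma$.

\subsection{The block is separated}

\begin{prop}\label{prop:separated}
The action of $\Gamma$ on $F(\A)$ is separated.
\end{prop}

We shall write $G_1$ as an amalgam of the two groups
\[
G_Y=\big\langle\,\E,C\ \big|\ e\cdot(e^+,t)=(e^-,t)\cdot[xt,a^t]\ \text{ for }e=(x,a),\ t\in T\,\big\rangle,\qquad H=F(\mathcal J)\rtimes\Gamma.
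\]

\begin{lemma}\label{lem:GY}
The group $G_Y$ is hyperbolic, and $F(C)\to G_Y$ is injective and a quasi-isometric embedding.
\end{lemma}

\begin{proof}
Let $\iota\colon Y_B\to Y$ be the gluing map. Let $\alpha_t\colon Y\to Y$ be the homotopy equivalence given by $x\mapsto xt$ and $(x,a)\mapsto[xt,a^t]$. Its lifts to universal covers are bijective on vertices. Form a $2$-complex $Z$ by attaching to $Y$, for each $t\in T$, a copy of $Y_B\times[0,1]$, using $\iota$ at the \emph{source} end and $\alpha_t\circ\iota$ at the \emph{target} end. The edge set of $Z$ is $\E\sqcup C$. Let $Z^+$ be obtained by joining a new vertex to every vertex of $Z$. Then $\pi_1(Z^+)=G_Y$.

The complex $Z^+$ is a graph of spaces. The vertex spaces are the components of $Y$ and the new vertex. The edge spaces are the components of the copies of $Y_B$, labelled by $T$, and the midpoints of the new edges.

The map $\iota$ is an immersion and is injective on edges. So all vertex and edge groups are finitely generated free groups, and the edge groups embed quasi-isometrically. In the universal cover, the edge spaces with a given label whose source is a given vertex space are subtrees of it. No two of them share an edge, and their vertices lying over $B$ are leaves. The edge spaces with a given label and target are the images of such a family under a lift of $\alpha_t$. This has two consequences.
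\begin{enumerate}[label=(\roman*)]
\item In the universal cover, the attaching maps of an edge space are injective on vertices.
\item Two distinct edge spaces with the same label and the same source, or with the same label and the same target, have stabilisers that intersect trivially.
\end{enumerate}

Suppose that a non-trivial element fixes a segment of length $m$ in the Bass--Serre tree. It has an axis in each of the $m+1$ vertex spaces, and these lie in one copy of the universal cover $\widetilde Z$. Forgetting the $V$-coordinate of the labels maps the $1$-skeleton of $\widetilde Z$ to the Cayley graph of $F(A)\rtimes\Gamma$. This map can be chosen compatible with the projections to $V$, and it sends vertex spaces isomorphically to fibres. By (ii) the segment spells a reduced word in $T^{\pm1}$, so the axes map to a ladder. For each of the $m$ edges, the axis at its source avoids the preimage of $B$. Hence at least $m/2$ lines do so, contrary to Proposition \ref{prop:cut}. By Theorem \ref{thm:BF}(a), $G_Y$ is hyperbolic.

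The edges in $C$ and the new edges form a graph with fundamental group $F(C)$. By (i), its universal cover maps to the Bass--Serre tree by a locally injective map, hence by an isometric embedding. This proves the last assertion.
\end{proof}

The group $H$ is the amalgam along $\Gamma$ of the groups $H_\nu=P_\nu\rtimes\Gamma$, for $\nu\in C\times\{1,2,3\}$. We view it as a star of groups. Its Bass--Serre tree has a vertex $o$ with stabiliser $\Gamma$, and the vertices outside the orbit of $o$ have a \emph{type} $\nu$.

\begin{lemma}\label{lem:H}
The group $H$ is hyperbolic. The map sending $c=(y,t)$ to $tu_c$ embeds $F(C)$ in $H$ as a malnormal, quasi-isometrically embedded subgroup, whose non-trivial elements move $o$ by at least $6$.
\end{lemma}

\begin{proof}
The action on $F(\mathcal J)$ is separated and $H$ is hyperbolic, by Lemma \ref{lem:pingpong} with $M=1$.

We have $tu_c=(tu_{c,1})u_{c,2}u_{c,3}$. So the segment $\sigma_c=[o,tu_co]$ has length $6$ and passes through vertices of types $(c,1),(c,2),(c,3)$. A reduced word in $C^{\pm1}$ gives a product in which consecutive factors lie in distinct sets $H_\nu\setminus\Gamma$. Hence the $F(C)$-translates of the segments $\sigma_c$ form a subtree $S$, which is a subdivision of the Cayley tree of $F(C)$. This proves everything except malnormality.

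Suppose that $F(C)\cap gF(C)g^{-1}\neq1$. Then $S\cap gS$ contains a line, and the line contains a vertex of some type $(c,2)$. The segment of radius $3$ about this vertex in the line equals both $h\sigma_c$ and $gh'\sigma_c$, for some $h,h'\in F(C)$. The element $h^{-1}gh'$ preserves $\sigma_c$ and all types, so it fixes $\sigma_c$ pointwise. It is therefore trivial, since $\Gamma$ is malnormal in $H_\nu$ by Lemma \ref{lem:S2}. Thus $g\in F(C)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:separated}]
Substituting $tu_c$ for $c=(y,t)$ turns the relations of $G_Y$ into \eqref{eq:action}. So $G_1=G_Y*_{F(C)}H$. By Lemmas \ref{lem:GY} and \ref{lem:H} and Theorem \ref{thm:BF}(a), $G_1$ is hyperbolic.

For \ref{S2} we check the remaining condition of Lemma \ref{lem:S2}. Suppose that a letter $e$ is conjugate in $G_1$ to $(e')^{\pm1}$. Since $F(\mathcal J)$ is a $\Gamma$-invariant free factor, either both letters lie in $\mathcal J$ or both lie in $\E$. In the first case they are conjugate in $H$, so $e=e'$. In the second case neither is conjugate into $H$, so each fixes a single vertex of the Bass--Serre tree of the amalgam. Hence the conjugating element lies in $G_Y$. There is a homomorphism $G_Y\to\Z^V$ that sends each edge of $Z$ to its boundary. So $e$ and $e'$ join the same two vertices of $Y$, and $e=e'$.

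For \ref{S1}, suppose that $v'=v^\gamma$, with $v\neq1$, $\gamma\neq1$ and $\syl(v)+\syl(v')\leq4$. The action on $F(\mathcal J)$ is separated, so both $v$ and $v'$ involve letters of $\E$. Split the cyclic word $\gamma^{-1}v\gamma (v')^{-1}$ into maximal subwords in $\E$ and the subwords between them. The former lie in $G_Y\setminus F(C)$, because $F(\E)\cap H=1$ in $G_1$. Each of the latter is a non-trivial element of $H$, made of at most one of $\gamma^{\pm1}$ and at most two powers of letters of $\mathcal J$. It moves $o$ by at most $4$, so it lies in $H\setminus F(C)$. By the normal form theorem for amalgams the cyclic word is non-trivial, a contradiction.
\end{proof}

\subsection{The inequality in the block}
For $x\in V$ and $k\leq d$, consider the following subsets of $\A^{\pm1}$:
\[
X_{x,k}=\big\{[x,a_{i,k}^{\pm1}]:1\le i\leq n\big\},\qquad X_x=\bigcup_kX_{x,k}.
\]
Let $\mathcal X$ be the family of all the $X_{x,k}$ and $X_x$. No member of $\mathcal X$ contains a letter together with its inverse, and $\sum_{X\in\mathcal X}|X|\leq4|\A|$.

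Given a representation of $G_1$ and a vector $\xi$, we write $b(f)=f\xi-\xi$ for $f\in F(\A)$, and $b(X)=\sum_{h\in X}b(h)$.

\begin{prop}\label{prop:blockineq}
If $d$ is large enough and $p$ is small enough, there is $\omega\colon\A\to[0,\infty)$ with $\sum_e\omega(e)\leq|\A|/10$ such that, for every representation of $G_1$ and every vector $\xi$,
\[
\langle\Delta_\A\xi,L\xi\rangle\geq\langle\Delta_\A\xi,\xi\rangle-\frac1{10}\sum_{X\in\mathcal X}\|b(X)\|^2-\sum_{e\in\A}\omega(e)\|b(e)\|^2.
\]
\end{prop}

\begin{proof}
We write $\Err(N)$ for a quantity whose absolute value is at most $\sum_e\omega(e)\|b(e)\|^2$, where $\omega\geq0$ is independent of the representation and of $\xi$, and $\sum_e\omega(e)$ is at most a bounded multiple of $N$. If $f,f'\in F(\A)$ have bounded length and $g\in G_1$, then the inner product of $b(f')$ with the $g$-translate of the vector $b(f)$ is $\Err(1)$.

\emph{An approximate representation of $G_0$.} Fix $k\leq d$. The free group $\mathbb F=F_n*\Gamma$ acts on $V$ on the right, with $a_i$ acting as $a_{i,k}$. Define $\theta\colon V\times\mathbb F\to G_1$ by
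\[
\theta(x,a_i)=(x,a_{i,k}),\qquad\theta(x,t)=\begin{cases}tu_{(x,t)}&x\notin B,\\ t&x\in B,\end{cases}
\]
and by the rule $\theta(x,ww')=\theta(x,w)\theta(xw,w')$. Then
\[
(\Pi(w)\Phi)(x)=\theta(x,w)\,\Phi(xw)
\]
is a representation of $\mathbb F$ on $\ell^2(V,\Hil)$, where $\Hil$ is the space containing $\xi$.

By \eqref{eq:action}, $\theta(x,a_it)=\theta(x,t\,a_i^t)$ unless $x$ or $xa_{i,k}$ lies in $B$. Here and below $a_i^g$ denotes an element of $F_n$. So if $w,w'\in\mathbb F$ are fixed elements with the same image in $G_0$, then $xw=xw'$ for all $x$, and
\begin{equation}\label{eq:almost}
\theta(x,w)=\theta(x,w')\quad\text{except for a bounded multiple of $|B|$ values of $x$.}
\end{equation}

\emph{Applying the sum of squares.} Let $\bar\xi\in\ell^2(V,\Hil)$ be the constant function with value $\xi$. Let $z=(z_i)$ with $z_i=(\Pi(a_i)-1)\bar\xi$, so that $z_i(x)=b((x,a_{i,k}))$. Read $J_g$, $D$ and $Q$ as matrices over $\R[\mathbb F]$. Then $Q$ is a sum of squares plus a fixed matrix whose entries are linear combinations of differences $w-w'$ as above. By \eqref{eq:almost}, $\langle\Pi(Q)z,z\rangle\geq\Err(|B|)$. Since $(\Pi(D)z)(x)=b(X_{x,k})$, this says
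\begin{equation}\label{eq:local}
\sum_gc_g\langle z-\Pi(J_g)z,z\rangle\geq\|z\|^2-\frac1{10}\sum_x\|b(X_{x,k})\|^2+\Err(|B|).
\end{equation}

\emph{Comparing with $L$.} Let $c_g\neq0$. The $i$-th entry of $\Pi(J_g)z$ is $(\Pi(g\,a_i^g)-\Pi(g))\bar\xi$. The elements $g\,a_i^g$ and $a_ig$ agree in $G_0$. Both $\theta(x,g\,a_i^g)$ and $\theta(x,a_ig)$ have the form $gf$, with $f\in F(\A)$ of bounded length. So \eqref{eq:almost} gives
\[
\langle\Pi(J_g)z,z\rangle=\sum_i\big\langle(\Pi(a_i)-1)\Pi(g)\bar\xi,z_i\big\rangle+\Err(|B|).
\]
Similarly $\theta(x,g)=gf_{x,g}$, where $f_{x,g}$ has bounded length and does not depend on $k$. Thus $\Pi(g)\bar\xi$ is the sum of the constant function $g\xi$ and of the function $\zeta_g(x)=gf_{x,g}\xi-g\xi$, whose value has norm $\|b(f_{x,g})\|$. The function $\sum_i(\Pi(a_i^{-1})-1)z_i$ takes the value $-b(X_{x,k})$ at $x$. Writing $\E_k$ for the set of edges with a label $a_{i,k}$, we obtain
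\[
\langle\Pi(J_g)z,z\rangle=\sum_{e\in\E_k}\langle(e-1)g\xi,b(e)\rangle-\sum_x\langle\zeta_g(x),b(X_{x,k})\rangle+\Err(|B|).
\]

Insert this in \eqref{eq:local} and sum over $k$. With $\zeta=\sum_gc_g\zeta_g$, we get
\[
\langle\Delta_\E\xi,L\xi\rangle\geq\langle\Delta_\E\xi,\xi\rangle-\frac1{10}\sum_{x,k}\|b(X_{x,k})\|^2-\sum_x\langle\zeta(x),b(X_x)\rangle+\Err(d|B|).
\]
Since $\|\zeta(x)\|^2=\Err(1)$, we have $|\langle\zeta(x),b(X_x)\rangle|\leq\frac1{10}\|b(X_x)\|^2+\Err(1)$. It matters here that $\zeta$ is the same for all $k$: these errors add up to $\Err(|V|)$ rather than $\Err(d|V|)$.

\emph{Counting the errors.} The vector $(e-1)g\xi$ is the $g$-translate of $b(e^g)$. So replacing $\E$ by $\A$ on both sides costs $\Err(|\mathcal J|)$, and $|\mathcal J|\leq9|T|(|V|+2nd|B|)$. The total error is $\Err(|V|+d|B|)$. Finally $|V|+d|B|\leq(1/d+p)|\A|$, which proves the proposition.
\end{proof}

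\section{Averaging over blocks}\label{sec:average}

In this section we prove Theorem \ref{thm:seed}. Fix $d$, $p$ and $\omega$ as in Proposition \ref{prop:blockineq}. Set $q=|\A|$ and $\omega(e^{-1})=\omega(e)$.

For an integer $\ell$, let $E=\A\times\Z/\ell$. A \emph{frame} $\kappa$ consists of a permutation $\sigma$ of $\A$ and of functions $\lambda\colon\A\to\Z/\ell$ and $\epsilon\colon\A\to\{\pm1\}$. It defines embeddings
\[
\iota_s\colon F(\A)\to F(E),\qquad\iota_s(e)=\big(\sigma(e),\lambda(e)+s\big)^{\epsilon(e)}\qquad(s\in\Z/\ell).
\]
The sets of letters used by the $\iota_s$ form a partition $\mathcal P_\kappa$ of $E$. The frame also defines a quadratic form in real variables $y_h$, $h\in E^{\pm1}$:
\[
\Theta_\kappa(y)=\sum_{s\in\Z/\ell}\bigg[\frac1{10}\sum_{X\in\mathcal X}\Big(\sum_{h\in X}y_{\iota_s(h)}\Big)^2+\frac12\sum_{h\in\A^{\pm1}}\omega(h)\,y_{\iota_s(h)}^2\bigg].
\]

\begin{lemma}\label{lem:frames}
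For large $\ell$ there are frames $\kappa_1,\dots,\kappa_M$ and a constant $R\geq0$ such that parts of $\mathcal P_{\kappa_i}$ and $\mathcal P_{\kappa_j}$ share at most one letter for $i\ne j$, and
\[
\frac1M\sum_j\Theta_{\kappa_j}(y)\leq\frac13\sum_hy_h^2+R\Big(\sum_hy_h\Big)^2\qquad\text{for all }y.
\]
\end{lemma}

\begin{proof}
We first bound the expectation of $\Theta_\kappa$ for a uniformly random frame. Each $\iota_s(h)$ is uniform in $E^{\pm1}$, which has $2q\ell$ elements. So the diagonal terms contribute at most
\[
\ell\Big(\frac{4q}{10}+\frac q{10}\Big)\frac1{2q\ell}\sum_hy_h^2=\frac14\sum_hy_h^2.
\]
For $r\in\A$, let $\mu_r$ be the mean of $y$ on $(\{r\}\times\Z/\ell)^{\pm1}$. Distinct elements $h,h'$ of a set $X\in\mathcal X$ involve distinct letters. Hence $\iota_s(h)$ and $\iota_s(h')$ are independent given $\sigma$, and
\[
\mathbb E\big[y_{\iota_s(h)}y_{\iota_s(h')}\big]=\frac1{q(q-1)}\sum_{r\neq r'}\mu_r\mu_{r'}\leq\frac1{q(q-1)}\Big(\frac1{2\ell}\sum_hy_h\Big)^2.
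\]
Therefore $\mathbb E\Theta_\kappa(y)\leq\frac14\sum y_h^2+R(\sum y_h)^2$ for some $R$.

Now choose $M=\lceil\ell^{2/5}\rceil$ independent random frames. Let $N$ be the symmetric matrix of $\frac1M\sum_j(\Theta_{\kappa_j}-\mathbb E\Theta_\kappa)$. Each $\Theta_\kappa$ is an orthogonal sum of copies of one fixed form, so its operator norm is independent of $\ell$. In the expansion of $\mathbb E\operatorname{tr}N^6$, the terms in which some index $j$ occurs exactly once vanish, and $O(M^3)$ terms remain. Thus $\mathbb E\operatorname{tr}N^6=O(\ell/M^3)\to0$. With probability tending to $1$ we have $\|N\|\leq\frac1{12}$, which gives the inequality.

If parts of two frames share two letters, then there are $r\neq r'$ for which $\lambda(\sigma^{-1}r)-\lambda(\sigma^{-1}r')$ takes the same value for both frames. The probability that this happens for some pair of frames is at most $M^2q^2/\ell$, which tends to $0$.
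\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seed}]
Take frames as in Lemma \ref{lem:frames}. For each $j$, the group $F(E)$ is the free product of the images of the embeddings $\iota_s$ of $\kappa_j$. Let a copy $\Gamma_j$ of $\Gamma$ act on each of these images as $\Gamma$ acts on $F(\A)$. Put
\[
F=F(E),\qquad F'=\Gamma_1*\dots*\Gamma_M,\qquad G=F\rtimes F'.
\]
By Proposition \ref{prop:separated} and Lemma \ref{lem:pingpong}, $G$ is hyperbolic.

Let $\xi$ be a vector in a representation of $G$, and put $y_h=h\xi-\xi$ for $h\in E^{\pm1}$. Then $\sum_h\|y_h\|^2=2\langle\Delta_E\xi,\xi\rangle$ and $\sum_hy_h=-\Delta_E\xi$. The forms $\Theta_\kappa$, and the inequality of Lemma \ref{lem:frames}, extend to vector-valued $y$ by summing over an orthonormal basis.

Let $L_j\in\R[\Gamma_j]$ be the copy of $L$. Each pair $(j,s)$ gives a homomorphism $G_1\to G$. Apply Proposition \ref{prop:blockineq} to it and sum over $s$, to get
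\[
\langle\Delta_E\xi,L_j\xi\rangle\geq\langle\Delta_E\xi,\xi\rangle-\Theta_{\kappa_j}(y).
\]
Averaging over $j$ and using Lemma \ref{lem:frames} yields
\[
\Big\langle\Delta_E\xi,\Big(\frac1M\sum_jL_j+R\Delta_E\Big)\xi\Big\rangle\geq\frac13\langle\Delta_E\xi,\xi\rangle.
\]
By Lemma \ref{lem:bochner}, $F\le G$ has relative property (T).
\end{proof}

\section{From the seed to a closed pseudomanifold}\label{sec:close}

It remains to prove Theorem \ref{thm:close} and to deduce the main results. Let $K$ be a finite aspherical simplicial $2$-complex and let $G=\pi_1(K)$.

\subsection{Thickening and reflecting}

\begin{lemma}[cf.\ \cite{MR,JS}]\label{lem:thicken}
The complex $K$ is homotopy equivalent to a compact oriented $3$-pseudomanifold with boundary, whose singular points are interior. It is also homotopy equivalent to a compact oriented $4$-manifold with boundary.
\end{lemma}

\begin{proof}
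Remove from $K$ small open cone neighbourhoods of the vertices. Thicken each truncated edge $e$ to $e\times D^2$, and each truncated triangle $\tau$ to $\tau\times[-1,1]$, and orient these pieces. For each side $e$ of $\tau$, glue the rectangle $e\times[-1,1]$ to $e\times\alpha$, where the arcs $\alpha\subset\partial D^2$ are disjoint. The direction of the identification $[-1,1]\cong\alpha$ can be chosen to match the orientations.

We obtain an oriented $3$-manifold in whose boundary the link of each vertex $v$ is thickened to a subsurface $R_v$. Coning off the $R_v$ gives a space homotopy equivalent to $K$. Instead, embed $R_v$ in a closed connected oriented surface, and glue in the cone on that surface along $R_v$. Both cones are contractible, so the homotopy type is the same, and now the cone point is interior.

For the $4$-manifold, attach $1$-handles and $2$-handles to $D^4$ according to a presentation complex homotopy equivalent to $K$.
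\end{proof}

Let $N$ be one of the two thickenings. Since $\partial N$ has dimension at most $3$, it has a triangulation $\mathcal L$ that is flag and has no induced $4$-cycles \cite{PS}. Let $S$ be its vertex set, and let $\widetilde{\mathcal L}$ be its preimage in the universal cover of $N$. This complex covers $\mathcal L$, so it is locally finite, flag, and has no induced $4$-cycles. The group $G$ acts freely on it. Let $W$ be the right-angled Coxeter group with nerve $\widetilde{\mathcal L}$, and set $\widehat\Lambda=W\rtimes G$.

We use the reflection trick in the following form \cite[Section 11.1]{Davis}. Take copies of $N$ indexed by $(\Z/2)^S$. For each $s\in S$, glue the copies that differ in the coordinate $s$ along the cell of $\partial N$ dual to $s$. The resulting space $P$ is aspherical, and $\pi_1(P)$ is the kernel of the natural map $\widehat\Lambda\to(\Z/2)^S$, which is trivial on $G$. Moreover $P$ is a manifold near the copies of $\partial N$.

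Thus $P$ is a closed $3$-pseudomanifold or a closed $4$-manifold. It is oriented by giving each copy of $N$ the sign of its index. The group $\pi_1(P)$ has finite index in $\widehat\Lambda$, and it retracts onto $G$ with kernel contained in $W$. Theorem \ref{thm:close} therefore follows from the next two lemmas.

\begin{lemma}
If $G$ is residually finite, then so is $\widehat\Lambda$.
\end{lemma}

\begin{proof}
Elements outside $W$ survive in $G$. Let $1\neq w\in W$, and let $U$ be a finite set of vertices of $\widetilde{\mathcal L}$ with $w\in\langle U\rangle$. Only finitely many $g\in G\setminus\{1\}$ move a vertex of $U$ to a vertex equal or adjacent to one in $U$. Choose a finite-index normal subgroup $G'$ avoiding them. Then $U$ spans isomorphic subgraphs in $\widetilde{\mathcal L}$ and in the finite complex $\widetilde{\mathcal L}/G'$. If $W'$ is the Coxeter group of the latter, then $w$ survives under $\widehat\Lambda\to W'\rtimes G/G'$. The target is virtually a finitely generated Coxeter group, hence residually finite.
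\end{proof}

\begin{lemma}
The group $\widehat\Lambda$ is hyperbolic relative to $G$. In particular it is hyperbolic if $G$ is.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the Cayley graph of $W$ with respect to the vertices of $\widetilde{\mathcal L}$. The group $\widehat\Lambda$ acts on it with one orbit of vertices, with vertex stabiliser $G$, with finitely many orbits of edges, and with finite edge stabilisers. By Bowditch's definition \cite{Bow}, we must show that $\mathcal K$ is hyperbolic and that each edge lies in finitely many circuits of any given length.

By Gromov's criterion \cite[Appendix I]{Davis}, the Davis complex with nerve $\mathcal L$ is CAT($-1$) when its cubes are small regular hyperbolic cubes. The same cubes make the Davis complex of $W$ a CAT($-1$) space, since its vertex links cover the previous ones. There are finitely many shapes of cells, so the $1$-skeleton $\mathcal K$ is hyperbolic.

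Let $U$ be the set of labels of a circuit. If $U$ spanned a disconnected subgraph of $\widetilde{\mathcal L}$, then $\langle U\rangle$ would be a free product. The circuit would lie in a coset of one factor and would not use all of $U$. So $U$ spans a connected subgraph. As $\widetilde{\mathcal L}$ is locally finite, there are finitely many circuits of a given length through a given edge.

Finally, a group that is hyperbolic relative to a hyperbolic subgroup is hyperbolic \cite[Corollary 2.41]{Osin}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{thm:three} and \ref{thm:four}]
Let $G=F\rtimes F'$ be given by Theorem \ref{thm:seed}. It is hyperbolic and residually finite, and its presentation complex is a finite aspherical $2$-complex. Let $P$ be the pseudomanifold or the manifold given by Theorem \ref{thm:close}, and let $\Lambda=\pi_1(P)$. Then (1) holds.

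Since $F\leq G\leq\Lambda$, the pair $F\le\Lambda$ has relative property (T). So $F$ has bounded orbits in every affine isometric action of $\Lambda$ on a Hilbert space \cite{Jol}. As $F$ is infinite, $\Lambda$ does not have the Haagerup property. It therefore has no metrically proper action on a CAT(0) cube complex \cite{NR}.

Suppose that $\Lambda$ were virtually RFRS \cite{Agol08}. Then some $f\in F$ would lie in a finite-index subgroup $\Lambda'$ and have non-zero image under a homomorphism $\Lambda'\to\Z$. Inducing the translation action of $\Lambda'$ on $\R$ would give an affine isometric action of $\Lambda$ in which $F$ has unbounded orbits. This proves (2).

A subgroup of $\Lambda$ with property (T) has trivial image in the free group $F'$. Its image in $G$ then lies in the free group $F$, and is trivial too. Being finitely generated, the subgroup lies in a finitely generated Coxeter group, so it is finite \cite{BJS}. This proves (3).
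\end{proof}

\end{document}
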